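\documentclass[12pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\title{The Points--Lines--Planes Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
How many planes can a finite set of points span, given the number of lines that it spans? Write $W_1$, $W_2$ and $W_3$ for the numbers of points, lines and planes of a matroid. The points--lines--planes conjecture, which goes back to Mason in 1972, asserts that $W_2^2\ge W_1W_3$, and in its sharp form that $W_2^2\ge \frac32\cdot\frac{W_1-1}{W_1-2}\,W_1W_3$. Seymour proved this for matroids with no five points on a line.

We prove the sharp form for all matroids. As a consequence we find all the multiplicative inequalities between $W_1$, $W_2$ and $W_3$ in rank $4$, and in each higher rank we determine the possible triples $(W_1,W_2,W_3)$ up to constant factors.
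\end{abstract}

\section{Introduction}

Let $M$ be a finite simple matroid of rank at least $3$. The main example is a finite set of points, not all collinear, in a projective space over some field. Let $W_k$ be the number of flats of $M$ of rank $k$. The flats of ranks $1$, $2$ and $3$ are the \emph{points}, \emph{lines} and \emph{planes} of $M$, and we regard lines and planes as sets of points. Two distinct points $p$ and $q$ lie on a unique line $pq$. A line and a point off it lie in a unique plane, and so do two distinct lines with a common point.

How large can $W_3$ be in terms of $W_1$ and $W_2$? Mason [7] conjectured that $W_k^2\ge W_{k-1}W_{k+1}$, and proposed some stronger inequalities of the same kind. Our subject is the case $k=2$, which is known as the \emph{points--lines--planes conjecture}. Its sharp form says that, for a given number of points, the ratio $W_2^2/(W_1W_3)$ is least when the points are in general position.

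\begin{conj}[Mason]\label{conj:plp}
For every simple matroid of rank at least $3$,
\begin{equation}\label{eq:plp}
W_2^2\ \ge\ \frac32\cdot\frac{W_1-1}{W_1-2}\,W_1W_3 .
\end{equation}
In particular, $W_2^2\ge W_1W_3$.
\end{conj}

Stonesifer [10] proved that $W_2^2\ge W_1W_3$ for graphic matroids, whose lines have at most three points. Seymour [9] extended this as follows.

\begin{thm}[Seymour]
If no line of $M$ has five or more points then \eqref{eq:plp} holds.
\end{thm}

For point sets in real space, Purdy [8] showed that $W_2^2\ge cW_1W_3$ for some absolute constant $c>0$, and Lund [6] obtained related estimates for flats of higher rank in real and complex space. These results depend on incidence theorems that fail over finite fields. For general matroids we know of no earlier proof that $W_2^2\ge cW_1W_3$ for any $c>0$. We prove the conjecture with no restriction on the matroid, in a slightly stronger form.

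\begin{thm}\label{thm:main}
For every simple matroid of rank at least $3$,
\begin{equation}\label{eq:main}
\frac{W_2^2}{W_1}\ \ge\ \frac32\,W_3+\sum_{L}\frac1{|L|},
\end{equation}
where the sum is over all lines. Consequently \eqref{eq:plp} holds, with equality if and only if every plane has exactly three points.
\end{thm}

Here is the idea of the proof. Each line picks one of its points at random, and the \emph{load} $w_a$ of a point $a$ is the expected number of lines that pick it. We arrange that in each plane, with probability at least $3/4$, two lines pick the same point. Two such lines determine the plane, so $\frac34W_3\le\frac12\sum_a w_a^2$. If all the loads were equal to $W_2/W_1$, this would give $W_2^2\ge\frac32W_1W_3$. In general the loads cannot be made equal, and the difficulty is to remove their variance from the bound. We do this by adding a correction to the count in each plane. In any single plane the corrected count still has mean at least $3/4$, but summed over all planes the corrections cancel the variance.

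Section 2 contains the proof of Theorem \ref{thm:main}, which needs nothing beyond the theorem of de Bruijn and Erd\H{o}s. In Section 3 we describe the triples $(W_1,W_2,W_3)$ that can occur, and state two conjectures.

\section{Proof of Theorem \ref{thm:main}}

Write $n=W_1$. A plane $\pi$ is a \emph{near-pencil} if $\pi\setminus\{c\}$ is a line for some $c\in\pi$. We use the following result of de Bruijn and Erd\H{o}s [2].

\begin{thm}[de Bruijn--Erd\H{o}s]\label{thm:dbe}
A simple matroid of rank $3$ has at least as many lines as points. If the two numbers are equal then it is a near-pencil or a projective plane of order at least $2$.
\end{thm}

A \emph{weighting} is a family of numbers $\alpha(p,L)\ge0$, one for each line $L$ and each $p\in L$, such that $\sum_{p\in L}\alpha(p,L)=1$ for every $L$. Given a weighting, each line $L$ independently \emph{picks} one of its points, picking $p$ with probability $\alpha(p,L)$. The \emph{load} of $p$ is $w_p=\sum_{L\ni p}\alpha(p,L)$, so that $\sum_pw_p=W_2$.

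We begin by choosing the weighting. Property (i) below is the usual condition for a balanced load, as in the work of Fujishige [3] and Hajek [4].

\begin{lem}\label{lem:weights}
There is a weighting with the following properties.
\begin{itemize}
\item[\rm(i)] If $\alpha(p,L)>0$ then $w_p\le w_q$ for all $q\in L$.
\item[\rm(ii)] For each plane $\pi$, the probability that the lines of $\pi$ all pick different points is at most $1/4$.
\end{itemize}
\end{lem}

\begin{proof}
We first check that (ii) holds whenever $\alpha(p,L)=\mu_p/\mu(L)$, where the $\mu_p$ are positive and $\mu(L)=\sum_{p\in L}\mu_p$. If $\pi$ has more lines than points then the probability is $0$. By Theorem \ref{thm:dbe} two cases remain, and in both the event in question is that every point of $\pi$ is picked by exactly one line of $\pi$.

Suppose that $\pi$ consists of a line $\ell=\{x_1,\dots,x_j\}$ and a point $c$. We may assume that $\mu_c=1$. The event occurs exactly when, for some $i$, the line $\ell$ picks $x_i$, the line $cx_i$ picks $c$, and each other line $cx_h$ picks $x_h$. Put $z=\mu(\ell)/j$. By the AM--GM inequality and the concavity of $x/(1+x)$, the probability is
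\[
\frac1z\prod_{i=1}^{j}\frac{\mu_{x_i}}{1+\mu_{x_i}}
\ \le\ \frac1z\Big(\frac z{1+z}\Big)^{j}
\ \le\ \frac z{(1+z)^2}\ \le\ \frac14 .
\]

Suppose instead that $\pi$ is a projective plane of order $q\ge2$. Each outcome in the event has probability $\prod_{p\in\pi}\mu_p/\prod_{L\subset\pi}\mu(L)$. By the AM--GM inequality this is greatest when the $\mu_p$ are equal, so we may assume that they are. Fix a line $\ell$ of $\pi$ and condition on the point that it picks. Each of the remaining $q$ points of $\ell$ must be picked by exactly one of the $q$ other lines of $\pi$ through it. These $q$ events depend on disjoint sets of lines, and each has probability $(q/(q+1))^q\le1/2$. So the probability is at most $2^{-q}\le1/4$.

Now let $\epsilon>0$, and choose $\theta\in\mathbb R^n$ to minimize
\[
\sum_L\log\Big(\sum_{p\in L}e^{\theta_p}\Big)+\frac\epsilon2\sum_p\theta_p^2 .
\]
The minimum exists because this function is continuous and tends to infinity with $\|\theta\|$. Let $\alpha^\epsilon$ be the weighting given by $\mu_p=e^{\theta_p}$, and let $w^\epsilon$ be its loads. Differentiating in $\theta_p$ gives $w^\epsilon_p=-\epsilon\theta_p$. Hence for any points $p$ and $p'$ of a line $L$ we have
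\[
\alpha^\epsilon(p,L)\le \exp\big((w^\epsilon_{p'}-w^\epsilon_p)/\epsilon\big).
\]
Let $\alpha$ be a limit of the $\alpha^\epsilon$ along some sequence $\epsilon\to0$. Then $\alpha$ satisfies (i) by this inequality, and (ii) by continuity.
\end{proof}

Fix such a weighting. From now on we consider only outcomes of positive probability, so each line picks a point whose load is least on that line. Put
\[
t=\frac1n\max_pw_p,\qquad \kappa=1+2t ,
\]
and let $g$ be the number of points of maximum load. A line that can pick one of these points consists entirely of them, so $g\cdot tn\le\binom g2$. Thus $g>2tn$, and so
\begin{equation}\label{eq:kappa}
t<\tfrac12,\qquad \kappa(n-g)\le(1+2t)(1-2t)n\le n .
\end{equation}

For points $a$ and $p$ define
\[
\tau_a(p)=\frac1n\max(w_a-w_p,\,0),
\]
and for a set $X$ of points write $\tau_a(X)=\sum_{p\in X}\tau_a(p)$. Then $0\le\tau_a(p)\le t$ and $\tau_a(a)=0$. Also, $\tau_a(L)=0$ whenever the line $L$ picks $a$.

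Given a plane $\pi$ and a point $a\in\pi$, let $k_a$ be the number of lines of $\pi$ that pick $a$, and set
\[
S_a=\tau_a(\pi),\qquad
E_a=\sum_{\{L,L'\}}\tau_a(L)\,\tau_a(L'),\qquad
B_a=\sum_{L\subset\pi,\ a\notin L}\ \max_{p\in L}\tau_a(p).
\]
The sum defining $E_a$ is over unordered pairs of distinct lines of $\pi$ through $a$. These four quantities all depend on $\pi$, but only $k_a$ is random. The corrected count mentioned in the introduction is
\[
\Psi(\pi)=\sum_{a\in\pi}\Psi_a,\qquad\text{where}\quad
\Psi_a=\binom{k_a}2-k_aS_a+\kappa E_a+B_a .
\]

To bound $B_a$ from below, we would like every set $T\subset\pi\setminus\{a\}$ to meet at least $|T|$ lines of $\pi$ that miss $a$. This can fail, but the next lemma shows that outside near-pencils it cannot fail by much, and that a failure forces every point to lie on many lines. The first step of the proof is the double count from Conway's proof of Theorem \ref{thm:dbe} (see [5, Chapter 19]).

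\begin{lem}\label{lem:hall}
Let $\pi$ be a plane that is not a near-pencil, and let $a\in\pi$. For $x\in\pi\setminus\{a\}$ let $r_x$ be the number of lines of $\pi$ that contain $x$ and miss $a$. Let $T\subset\pi\setminus\{a\}$, and let $m$ be the number of lines of $\pi$ that meet $T$ and miss $a$. Suppose that $m<|T|$, and that $|\pi\setminus T|\ge u$ for some positive integer $u$. Then $m\ge\frac u{u+1}|T|$, and $r_x\ge u$ for every $x\in\pi\setminus\{a\}$.
\end{lem}

\begin{proof}
All lines in this proof are lines of $\pi$. A point $x\ne a$ lies on exactly $r_x+1$ lines. Hence $r_x\ge1$, and any line missing $x$ has at most $r_x+1$ points. Let $\mathcal L$ be the set of lines that meet $T$ and miss $a$, so that $|\mathcal L|=m\ge1$.

No line $\ell\in\mathcal L$ contains $T$. Indeed, if one did, we could choose $c\in\pi\setminus(\ell\cup\{a\})$, since $\pi$ is not a near-pencil. The lines $cx$ with $x\in T$ would be distinct, and at most one of them would contain $a$. Together with $\ell$ they would give $m\ge|T|$.

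Summing over the pairs $(p,\ell)\in T\times\mathcal L$ with $p\notin\ell$, we therefore have
\[
\sum\frac1{|T|(m-r_p)}\ \le\ 1\ =\ \sum\frac1{m(|T|-|\ell\cap T|)} .
\]
So for one of these pairs $|T|\,r_p\le m\,|\ell\cap T|$. Fix this pair and put $s=r_p$. Since $m<|T|$, we have $s<|\ell\cap T|\le|\ell|\le s+1$. It follows that $\ell\subset T$, that $|\ell|=s+1$, and that every line through $p$ meets $\ell$. Moreover $m\ge\frac s{s+1}|T|$.

Write $\ell=\{x_0,\dots,x_s\}$, with indices modulo $s+1$. The lines $px_i$ cover $\pi$, and $px_i$ misses $x_{i+1}$, so $|\pi|\le1+\sum_ir_{x_i}$. Counting the members of $\mathcal L$ that meet $\ell$ gives $m\ge1+\sum_i(r_{x_i}-1)$. Therefore
\[
|\pi|\le m+s+1\le|T|+s .
\]
Thus $u\le s$, which proves the first assertion.

Now let $x\in\pi\setminus\{a\}$. If $x\notin\ell$ then $r_x\ge|\ell|-1=s\ge u$. Suppose that $x\in\ell$. There are $r_x$ lines through $x$ other than $\ell$. Let $\ell'$ be a longest of them, with $s'+1$ points, say. Then
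\[
|\pi|\le s+1+r_xs' .
\]
If $s'=1$ this gives $r_x\ge|\pi\setminus\ell|\ge u$, so assume that $s'\ge2$. There are $ss'$ lines joining a point of $\ell\setminus\{x\}$ to a point of $\ell'\setminus\{x\}$. None of them contains $x$, and at most $s$ of them contain $a$. Adding the $r_x$ members of $\mathcal L$ through $x$, we get $m\ge ss'-s+r_x$. Since $|\pi|\ge|T|+u\ge m+1+u$, we conclude that
\[
(s-r_x)(s'-1)\le s-u .
\]
As $u\le s$ and $s'\ge2$, this is impossible if $r_x<u$.
\end{proof}

We can now bound the contribution of a single point.

\begin{lem}\label{lem:point}
Let $\pi$ be a plane that is not a near-pencil, let $a\in\pi$, and let $u_a$ be the number of points of $\pi$ whose load is at least $w_a$. Then
\[
\Psi_a\ge-\frac1{2u_a(u_a+1)},
\]
and $\Psi_a\ge0$ if $k_a=0$.
\end{lem}

\begin{proof}
We drop the subscript $a$. If $k=0$ or $S=0$ then clearly $\Psi\ge0$, so assume that $k\ge1$ and $S>0$. On each of the $k$ lines of $\pi$ that pick $a$, choose a point other than $a$, and call these points $b_1,\dots,b_k$. Their loads are at least $w_a$, so $k\le u-1$.

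Let $L^*$ be a line of $\pi$ through $a$ for which $\sigma=\tau(L^*)$ is greatest. The numbers $\tau(L)$, over the lines $L$ of $\pi$ through $a$, add up to $S$. Hence $0<\sigma\le S$ and
\begin{equation}\label{eq:E}
E\ge\tfrac12S(S-\sigma).
\end{equation}
For $\lambda\ge0$ let $T_\lambda=\{p\in\pi:\tau(p)>\lambda\}$, and let $m_\lambda$ be the number of lines of $\pi$ that meet $T_\lambda$ and miss $a$. Then $|\pi\setminus T_\lambda|\ge u$, and
\begin{equation}\label{eq:levels}
S=\int_0^\infty|T_\lambda|\,d\lambda,\qquad B=\int_0^\infty m_\lambda\,d\lambda .
\end{equation}
A line missing $a$ meets $L^*$ at most once, so with $r_x$ as in Lemma \ref{lem:hall} we also have
\begin{equation}\label{eq:degrees}
B\ge\sum_{x\in L^*\setminus\{a\}}r_x\,\tau(x).
\end{equation}

\medskip\noindent
\emph{Case 1: $m_\lambda\ge|T_\lambda|$ for all $\lambda$.} Then $B\ge S$ by \eqref{eq:levels}. Since $\sigma>0$, the line $L^*$ does not pick $a$, so it contains none of the $b_i$. For $x\in L^*\setminus\{a\}$ let $c_x$ be the number of pairs $i<j$ with $x\in b_ib_j$. The lines $xb_i$ miss $a$, and at least $k-c_x$ of them are distinct, so $r_x\ge k-c_x$. Also $\sum_xc_x\le\binom k2$. Thus \eqref{eq:degrees} gives $B\ge k\sigma-t\binom k2$. Using \eqref{eq:E} we get $-\Psi\le f(\sigma)$, where
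\[
f(y)=kS-\binom k2-\frac\kappa2S(S-y)-\max\Big(S,\ ky-t\binom k2\Big).
\]
The function $f$ is increasing up to $y_0=S/k+t(k-1)/2$ and affine from there on. As $\sigma\le S$, it follows that $f(\sigma)\le\max(f(y_0),f(S))$. Now $f(S)\le(t-1)\binom k2\le0$, while
\[
f(y_0)=-\frac{k-1}2\Big(k+\frac{\kappa S^2}k-\Big(2+\frac{\kappa t}2\Big)S\Big).
\]
Here $k+\kappa S^2/k\ge2\sqrt\kappa\,S$, and $t<1/2$ gives $2+\kappa t/2\le2+t\le2\sqrt\kappa$. So $f(y_0)\le0$ as well, and $\Psi\ge0$.

\medskip\noindent
\emph{Case 2: $m_\lambda<|T_\lambda|$ for some $\lambda$.} Put $c=u/(u+1)$. By Lemma \ref{lem:hall} we have $r_x\ge u$ for all $x\in\pi\setminus\{a\}$, and $m_\lambda\ge c|T_\lambda|$ for all $\lambda$. So \eqref{eq:levels} and \eqref{eq:degrees} give $B\ge\max(cS,u\sigma)$. Since $\kappa\ge1$, we get $-\Psi\le h(\sigma)$, where
\[
h(y)=kS-\binom k2-\frac12S(S-y)-\max(cS,\ uy).
\]
As before, $h(\sigma)\le\max(h(y_1),h(S))$, where $y_1=S/(u+1)$. We have $h(S)\le(k-u)S\le0$, and
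\[
h(y_1)=(k-c)S-\frac c2S^2-\binom k2
\ \le\ \frac{(k-c)^2}{2c}-\binom k2
\ =\ \frac12\Big(c-\frac{k(u-k)}u\Big).
\]
Since $1\le k\le u-1$, this is at most $\frac12\big(\frac u{u+1}-\frac{u-1}u\big)=\frac1{2u(u+1)}$.
\end{proof}

The losses allowed by Lemma \ref{lem:point} add up to at most $1/4$, which is exactly what we can afford.

\begin{lem}\label{lem:plane}
Every plane $\pi$ satisfies $\mathbb E\,\Psi(\pi)\ge3/4$.
\end{lem}

\begin{proof}
Let $T$ be the set of points of $\pi$ whose load is least in $\pi$. For $a\in T$ the function $\tau_a$ vanishes on $\pi$, so $\Psi_a=\binom{k_a}2$. If $T=\pi$ then the result follows from Lemma \ref{lem:weights}(ii).

Assume that $T\ne\pi$. We show that $\Psi(\pi)\ge3/4$ for every outcome. First, at least $|T|+1$ lines of $\pi$ meet $T$. This is clear if $|T|=1$. Otherwise we can choose $c\in\pi\setminus T$ such that $T\cup\{c\}$ is not collinear. By Theorem \ref{thm:dbe} this set spans at least $|T|+1$ lines, and each of them meets $T$. Every line of $\pi$ that meets $T$ picks a point of $T$, so
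\begin{equation}\label{eq:lowest}
\sum_{a\in T}\Psi_a=\sum_{a\in T}\binom{k_a}2\ge1 .
\end{equation}

Suppose that $\pi$ is a near-pencil, consisting of a line $\ell$ and a point $c$. By \eqref{eq:lowest} it is enough to show that $\sum_{a\in\pi}k_aS_a\le\sum_{a\in\pi}B_a$. Let $b\in\ell$. The lines of $\pi$ that miss $b$ are the lines $cx$ with $x\in\ell\setminus\{b\}$, so
\[
B_b\ge\max\big(\tau_b(\ell),\tau_b(c)\big).
\]
If $\ell$ picks $b$ then $\tau_b(\ell)=0$, and if $bc$ picks $b$ then $\tau_b(c)=0$. As $S_b=\tau_b(\ell)+\tau_b(c)$, it follows that $k_bS_b\le B_b$. It remains to account for $k_cS_c$, and we may assume that $S_c>0$. Let $b$ be any of the $k_c$ points of $\ell$ for which $bc$ picks $c$. Then $w_b\ge w_c$, so $\tau_b(\ell)\ge\tau_c(\ell)=S_c>0$, and hence $\ell$ does not pick $b$. Thus $k_b=0$ and $B_b-k_bS_b\ge S_c$. Summing over these $k_c$ points gives what we need.

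Finally, suppose that $\pi$ is not a near-pencil. List its points as $a_1,a_2,\dots$ in non-increasing order of load, so that $u_{a_i}\ge i$, and put $d_i=\max(-\Psi_{a_i},0)$. Lemma \ref{lem:point} gives $d_i\le\frac1{2i(i+1)}$. It also gives $d_1+d_2\le1/12$, as follows. If $u_{a_1}=1$ then no line of $\pi$ picks $a_1$, so $d_1=0$. If $u_{a_1}=2$ then $a_1a_2$ is the only line of $\pi$ that can pick $a_1$ or $a_2$, so one of $d_1,d_2$ is $0$ and the other is at most $1/12$. If $u_{a_1}\ge3$ then both are at most $1/24$. By \eqref{eq:lowest},
\[
\Psi(\pi)\ \ge\ 1-\frac1{12}-\sum_{i\ge3}\frac1{2i(i+1)}\ =\ \frac34 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a point $a$. We add up each of the four terms of $\Psi_a$ over the planes containing $a$. Sums over $p$ now run over all points of $M$.

Two distinct lines through $a$ lie in exactly one plane, and they pick independently. Hence
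\[
\sum_{\pi\ni a}\mathbb E\binom{k_a}2=\frac12w_a^2-\frac12\sum_{L\ni a}\alpha(a,L)^2 .
\]
If $\alpha(a,L)>0$ then $\tau_a(L)=0$, and the planes containing $L$ partition the points off $L$. Hence
\[
\sum_{\pi\ni a}\mathbb E\,k_aS_a=w_a\sum_p\tau_a(p).
\]
At most $n-g$ points have $\tau_a(p)>0$. So by the Cauchy--Schwarz inequality and \eqref{eq:kappa},
\[
\sum_{\pi\ni a}\kappa E_a\le\frac\kappa2\Big(\sum_p\tau_a(p)\Big)^2\le\frac n2\sum_p\tau_a(p)^2 .
\]
Each line missing $a$ lies in exactly one plane with $a$. By Lemma \ref{lem:weights}(i), $\alpha(p,L)$ is positive only when $p$ maximizes $\tau_a$ on $L$. Hence
\[
\sum_{\pi\ni a}B_a\le\sum_L\max_{p\in L}\tau_a(p)=\sum_L\sum_{p\in L}\alpha(p,L)\tau_a(p)=\sum_pw_p\tau_a(p).
\]
Since $(w_a-w_p)\tau_a(p)=n\tau_a(p)^2$, these four estimates combine to give
\[
\sum_{\pi\ni a}\mathbb E\,\Psi_a\le\frac12w_a^2-\frac12\sum_{L\ni a}\alpha(a,L)^2-\frac n2\sum_p\tau_a(p)^2 .
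\]

Now sum over $a$. We have
\[
n\sum_a\sum_p\tau_a(p)^2=\frac1n\sum_{\{a,p\}}(w_a-w_p)^2=\sum_aw_a^2-\frac{W_2^2}n ,
\]
where the middle sum is over unordered pairs. Also $\sum_{a\in L}\alpha(a,L)^2\ge1/|L|$ for each line $L$. So Lemma \ref{lem:plane} yields
\[
\frac34W_3\ \le\ \sum_\pi\mathbb E\,\Psi(\pi)\ \le\ \frac{W_2^2}{2n}-\frac12\sum_L\frac1{|L|},
\]
which is \eqref{eq:main}.

To deduce \eqref{eq:plp}, note that $\sum_L|L|\le\sum_L|L|(|L|-1)=n(n-1)$. By the Cauchy--Schwarz inequality,
\[
\sum_L\frac1{|L|}\ge\frac{W_2^2}{n(n-1)} ,
\]
and substituting this in \eqref{eq:main} gives \eqref{eq:plp}. Equality in \eqref{eq:plp} forces every line to have two points, so that $W_2=\binom n2$. In that case \eqref{eq:plp} reads $W_3\le\binom n3$, and equality means that every plane has three points. Conversely, if every plane has three points then $W_2=\binom n2$ and $W_3=\binom n3$, and equality holds.
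\end{proof}

\section{Further properties of $(W_1,W_2,W_3)$}

Are there other inequalities between the numbers of points, lines and planes? Trivially $W_2\le W_1^2$. Braden, Huh, Matherne, Proudfoot and Wang [1] proved the top-heavy conjecture of Dowling and Wilson: in a matroid of rank $r$ we have $W_i\le W_j$ whenever $i\le j\le r-i$. We show that Theorem \ref{thm:main} supplies the only multiplicative inequality missing from this list.

As usual, $U_{r,N}$ denotes the matroid of $N$ points in general position in rank $r$. The flats of a direct sum are the unions of a flat from each summand, so its sequence $(W_k)$ is the convolution of the sequences of the summands.

\begin{thm}
Let $a$, $b$ and $c$ be real numbers. The inequality $W_1^aW_2^bW_3^c\ge1$ holds for all simple matroids of rank $4$ if and only if it is a product of non-negative powers of the inequalities
\[
\frac{W_1^2}{W_2}\ge1,\qquad \frac{W_2^2}{W_1W_3}\ge1,\qquad \frac{W_3}{W_1}\ge1 .
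\]
\end{thm}

\begin{proof}
We have seen that these three inequalities hold. Their exponent vectors form a basis of $\mathbb R^3$, so $W_1^aW_2^bW_3^c$ is a product of real powers of the three ratios. The matroids $U_{2,N}\oplus U_{2,2}$, \ $U_{2,N}\oplus U_{2,N}$ and $U_{4,N}$ have $(W_1,W_2,W_3)$ equal to
\[
(N+2,\ 2N+2,\ N+2),\qquad(2N,\ N^2+2,\ 2N),\qquad\Big(N,\ \binom N2,\ \binom N3\Big)
\]
respectively. As $N\to\infty$ in the $i$th family, the $i$th ratio tends to infinity while the other two stay between positive constants. So if the inequality always holds then none of the three powers is negative.
\end{proof}

In higher rank we can say more. Let
\[
\mathcal R=\{(x,y,z)\in\mathbb R^3:\ 1\le x\le y\le x^2,\ \ y\le z\le y^2/x\}.
\]

\begin{thm}
Let $r\ge5$. Every simple matroid of rank $r$ has $(W_1,W_2,W_3)\in\mathcal R$. Conversely, there is a constant $C_r$ such that for each $(x,y,z)\in\mathcal R$ some real-representable simple matroid of rank $r$ has
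\[
x\le W_1\le C_rx,\qquad y\le W_2\le C_ry,\qquad z\le W_3\le C_rz .
\]
\end{thm}

\begin{proof}
For $r\ge5$ the top-heavy theorem gives $W_1\le W_2\le W_3$, so the first statement follows from Theorem \ref{thm:main} and the trivial bound on $W_2$.

For the converse, put $N=\lceil x\rceil+1$, \ $m=\lceil y/x\rceil+1$ and $j=\lceil z/y\rceil$, so that $1\le j\le m\le N$. Let $Q$ be a configuration in the real plane consisting of $m$ points on a line and $j$ further points in general position. It has $v=m+j$ points and $b=1+mj+\binom j2$ lines, and $mj\le b\le2mj$. The matroid $U_{2,N}\oplus Q$ has rank $5$, and
\[
W_1=N+v,\qquad W_2=1+Nv+b,\qquad W_3=v+Nb+1 .
\]
These numbers are at least $N$, $Nm$ and $Nmj$ respectively, and at most five times as large. Since $x\le N\le3x$, \ $y\le Nm\le9y$ and $z\le Nmj\le18z$, this settles the case $r=5$. For larger $r$ we add $r-5$ coloops. Each one replaces $W_k$ by $W_k+W_{k-1}$, and so at most doubles $W_1$, $W_2$ and $W_3$.
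\end{proof}

Two questions are left open. The first concerns matroids with few lines. In the extremal examples for \eqref{eq:plp}, every pair of points spans its own line. On the other hand, the ratio $W_2^2/(W_1W_3)$ for $U_{2,N}\oplus U_{m,m}$ tends to $2$ when $m$ and $N/m$ both tend to infinity. We expect that this is the least possible when lines are scarce.

\begin{conj}
For every $\epsilon>0$ there is a $\delta>0$ such that every simple matroid with $W_2\le\delta W_1^2$ satisfies $W_2^2\ge(2-\epsilon)W_1W_3$.
\end{conj}

The second concerns flats of higher rank. Theorem \ref{thm:main} shows that $W_3/W_2$ is at most the average load $W_2/W_1$, and it seems likely that the same is true of all the later ratios.

\begin{conj}
Every simple matroid satisfies $W_1W_{k+1}\le W_2W_k$ for all $k\ge2$.
\end{conj}

\section{References}

\noindent[1] T. Braden, J. Huh, J. P. Matherne, N. Proudfoot and B. Wang, Singular Hodge theory for combinatorial geometries, arXiv:2010.06088.

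\medskip\noindent[2] N. G. de Bruijn and P. Erd\H{o}s, On a combinatorial problem, Indag. Math. \textbf{10} (1948), 421--423.

\medskip\noindent[3] S. Fujishige, Lexicographically optimal base of a polymatroid with respect to a weight vector, Math. Oper. Res. \textbf{5} (1980), 186--196.

\medskip\noindent[4] B. Hajek, Performance of global load balancing by local adjustment, IEEE Trans. Inform. Theory \textbf{36} (1990), 1398--1414.

\medskip\noindent[5] J. H. van Lint and R. M. Wilson, \emph{A Course in Combinatorics}, second edition, Cambridge University Press, 2001.

\medskip\noindent[6] B. Lund, Essential dimension and the flats spanned by a point set, Combinatorica \textbf{38} (2018), 1149--1174.

\medskip\noindent[7] J. H. Mason, Matroids: unimodal conjectures and Motzkin's theorem, in \emph{Combinatorics} (D. J. A. Welsh and D. R. Woodall, eds.), Institute of Mathematics and its Applications, 1972, 207--220.

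\medskip\noindent[8] G. Purdy, Two results about points, lines and planes, Discrete Math. \textbf{60} (1986), 215--218.

\medskip\noindent[9] P. D. Seymour, On the points-lines-planes conjecture, J. Combin. Theory Ser. B \textbf{33} (1982), 17--26.

\medskip\noindent[10] J. R. Stonesifer, Logarithmic concavity for edge lattices of graphs, J. Combin. Theory Ser. A \textbf{18} (1975), 36--46.

\end{document}
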